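\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\rin}{\mathrm{in}}
\newcommand{\rout}{\mathrm{out}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
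\DeclareMathOperator{\supp}{supp}

\title{Extreme eigenvalues of sums of independent rank-one matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all eigenvalues of a sum of independent rank-one matrices lie near the support of an explicit deterministic measure, provided that no fixed direction is likely to have a large overlap with a summand. The summands may be as large as the sum, and no concentration of quadratic forms is assumed. This yields the Bai--Yin law for isotropic samples of almost constant length, under a condition on one-dimensional marginals that is optimal up to logarithms, and in particular for random product states of a growing number of qubits.
\end{abstract}

\section{Introduction}

Let $y_1,\dots,y_n$ be independent random vectors in $\C^N$, and let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of
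\begin{equation}\label{H0}
H=\sum_{a=1}^n y_ay_a^*\,.
\end{equation}
The basic example is the sample covariance matrix of an isotropic vector: the $y_a$ are copies of a vector $y$ with $\E yy^*=I/N$ and $|y|\approx1$, and $n/N\to\phi\in(0,\infty)$. If $\sqrt N y$ has i.i.d.\ coordinates with finite fourth moment, the eigenvalue distribution converges to the Marchenko--Pastur law \cite{MP}, and the extreme eigenvalues converge to its edges \cite{YBK,BY}:
\begin{equation}\label{BY}
\lambda_1\longrightarrow(1+\sqrt\phi)^2\,,\qquad \lambda_{n\wedge N}\longrightarrow(1-\sqrt\phi)^2\,.
\end{equation}
This is the \emph{Bai--Yin law}. We ask when it, and its analogues for general covariances, survive dependence between the coordinates of $y$.

The known results fall into three groups. If one only assumes a bound on $|y|$, the inequalities of Rudelson \cite{Rud} and Tropp \cite{Tro} control $\lambda_1$ up to a logarithmic factor, which cannot be removed in general. Under the same assumption, Marcus, Spielman and Srivastava \cite{MSS} obtain the sharp constant, but only with positive probability. A second group of results \cite{ALPT,SV,Tik} removes the logarithm under moment assumptions. It culminates in the theorem of Tikhomirov \cite{Tik}, which only needs bounded moments of order $p>4$ for the marginals $\sqrt N v^*y$. These bounds have the right order, but contain unspecified constants.

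The third group gives sharp constants with high probability. Chafa\"i and Tikhomirov \cite{CT} assume that $|Py|^2$ concentrates for every orthogonal projection $P$ of large rank. Local laws and edge universality \cite{PY,FMPW,CL} are known under stronger concentration of the quadratic forms $y^*Ty$. In another direction, the theory of intrinsic freeness \cite{BBH,BH} locates the spectrum of a general sum of independent matrices whose summands are small. Applied to \eqref{H0} in the isotropic case, this requires $n$ to exceed $N$ by a power of $\log N$.

A simple model shows what these results leave out. Let
\begin{equation}\label{product}
y=x_1\otimes\dots\otimes x_k\,,\qquad N=d^k\,,
\end{equation}
where the $x_i$ are independent and uniform on the unit sphere of $\C^d$. Ambainis, Harrow and Hastings \cite{AHH} proved the first limit in \eqref{BY} for fixed $k$ and $d\to\infty$, and conjectured the second one for $\phi\le1$. For growing $k$, the limiting eigenvalue distribution of such models was studied in \cite{CYY,Y1,Y2}. Consider now qubits, $d=2$. A marginal of $y$ can have kurtosis $(4/3)^k$, which is a power of $N$. Moreover, if $P$ projects the first qubit onto a line, then $|Py|^2$ is uniform on $[0,1]$. So neither the second nor the third group applies, and we know of no earlier proof even that $\lambda_1$ stays bounded.

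In this paper we show that neither bounded marginal moments nor concentration of quadratic forms is needed. If $|y|$ concentrates, then \eqref{BY} holds as soon as
\begin{equation}\label{intro_cond}
\sup_{|v|=1}\E|v^*y|^p\le N^{-2-c}
\end{equation}
for some fixed $p$ and $c>0$. The exponent $2$ is optimal. Condition \eqref{intro_cond} contains the hypothesis of \cite{Tik}, and it holds for \eqref{product} with $p=8$, uniformly in $d$ and $k$. We deduce this from a nonasymptotic theorem for \eqref{H0} plus a deterministic matrix. There the $y_a$ may have different laws, arbitrary covariances and fluctuating lengths, and eigenvalues are excluded from every gap of a deterministic set. The precise statements are in Section~\ref{sec:results}.

The proof follows the scheme that He and Knowles \cite{HK} developed for mesoscopic linear statistics of Wigner matrices. One derives a self-consistent equation for an expectation by expanding in the independent variables, bounds its error terms by high-probability estimates on the resolvent, and uses the equation under the Helffer--Sj\"ostrand integral. In \cite{HK} the expansion is in cumulants, and the second one dominates. Here all orders have the same size, and we sum them with the rank-one resolvent identity. The argument has two steps.

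In the first step, in Section~\ref{sec:resolvent}, we compare entries of the resolvent with a deterministic matrix. This requires control of $y_a^*R^{(a)}y_a$, where $R^{(a)}$ is the resolvent with $y_a$ removed. Usually one conditions on $R^{(a)}$ and uses concentration in $y_a$. We condition on $y_a$ instead, and use that a fixed entry of $R^{(a)}$ depends little on each of the other samples.

In the second step, in Section~\ref{sec:outliers}, we estimate $\E\tr f(H)$ for $f$ vanishing near the limiting spectrum, as Haagerup and Thorbj{\o}rnsen did for Gaussian matrices \cite{HT}; see also \cite{BS}. The first step has a relative error far larger than $1/N$, so it cannot detect a single eigenvalue. We therefore split $R^{(a)}$ into a part that is holomorphic near the support of $f$ and a part that comes from the outliers. The former drops out of the Helffer--Sj\"ostrand integral exactly. In the latter we linearize the equation, and find that the expected number of outliers in a set is at most half of that in a slightly larger set. About $\log N$ iterations finish the proof. Error terms proportional to the spectral mass outside the support are familiar from local laws near the edge, for example \cite{EKYY}.

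Section~\ref{sec:tools} collects standard tools, Section~\ref{sec:det} treats the deterministic equation, and Section~\ref{sec:BY} derives the Bai--Yin law.

\subsection*{Conventions}
Unless stated otherwise, $C$ and $c$ are universal positive constants, also when they appear as exponents, and may change between occurrences. We write $|v|$ for the Euclidean norm, $\|T\|$ for the operator norm, $\|X\|_p=(\E|X|^p)^{1/p}$, and $\im T=(T-T^*)/2\ii$. The norm $\|h\|_{C^j}$ is the largest of the supremum norms of $h,h',\dots,h^{(j)}$.

\section{Results}\label{sec:results}

We work with the following class of matrices, which includes real ones.

\begin{definition}[Rank-one sum]\label{def:model}
A \emph{rank-one sum} is an $N\times N$ matrix
\[
H=A+\sum_{a=1}^ny_ay_a^*\,,
\]
where $A=A^*$ is deterministic, $y_1,\dots,y_n\in\C^N$ are independent, and, with $\Sigma:=\sum_a\E y_ay_a^*$,
\begin{equation}\label{norm}
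\|A\|\le1\,,\qquad \|\Sigma\|\le1\,,\qquad |y_a|\le1\quad\text{almost surely}.
\end{equation}
For $p\ge2$ we set
\begin{equation}\label{delta}
\delta_p:=\biggl(\sum_{a=1}^n\sup_{|v|=1}\E|v^*y_a|^p\biggr)^{1/p}\,,\qquad \gamma_p:=p^{3/2}\delta_p\,.
\end{equation}
\end{definition}

The bound $1$ in \eqref{norm} is a normalization. Any other fixed bound reduces to it by rescaling $H$, and only the multiplicative constants below change.

Let $\nu$ be the sum of the laws of the $y_a$, with any mass at the origin removed. For $\im z>0$ consider the equation
\begin{equation}\label{MDE}
M^{-1}=A-z+\Phi(M)\,,\qquad \Phi(M):=\int\frac{yy^*}{1+y^*My}\,\nu(\dd y)\,,\qquad \im M>0\,.
\end{equation}
We show in Section~\ref{sec:det} that it has a unique solution $M(z)$, and that
\[
M(z)=\int\frac{\rho(\dd\lambda)}{\lambda-z}
\]
for a measure $\rho$ with values in the positive semidefinite matrices and $\rho(\R)=I$. We put $S:=\supp\rho\subset[-1,5]$. If $A=0$, $\Sigma=\phi I$ and $|y_a|=1$, then \eqref{MDE} has a scalar solution, and $\rho$ is the Marchenko--Pastur law times $I$.

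The first result compares $\rho$ with the spectral measure of $H$.

\begin{theorem}[Entries of smooth functions]\label{thm:entries}
Let $H$ be a rank-one sum and $p\ge2$. For all deterministic unit vectors $v,w$ and all $h\in C^{10}(\R)$,
\begin{equation}\label{entries}
\biggl\|v^*\biggl(h(H)-\int h\,\dd\rho\biggr)w\biggr\|_p\le C\gamma_p\|h\|_{C^{10}}\,.
\end{equation}
\end{theorem}

In particular, for small $\gamma_p$ there are eigenvalues near every interval to which $\rho$ gives appreciable mass. Our main result is the converse.

\begin{theorem}[Absence of outliers]\label{thm:main}
Let $H$ be a rank-one sum. For all $p\ge2$, $\varepsilon\in(0,1)$ and integers $L\ge1$,
\begin{equation}\label{main}
\P\bigl(H\text{ has an eigenvalue }\lambda\text{ with }\dist(\lambda,S)\ge\varepsilon\bigr)\le 3N2^{-L}+N\bigl(C\gamma_p(L/\varepsilon)^C\bigr)^p\,.
\end{equation}
\end{theorem}

With $L\asymp\log N$ and $p\le\log N$, the spectrum thus lies within $(N^{1/p}\delta_p)^c(\log N)^C$ of $S$ with high probability. The edges of $S$ can be estimated without solving \eqref{MDE}.

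\begin{proposition}[Location of $S$]\label{prop:S}
\begin{enumerate}
\item[(i)] For every positive definite $Z$,
\[
\min S\ge\lambda_{\min}\biggl(A-Z^{-1}+\int\frac{yy^*\,\nu(\dd y)}{1+y^*Zy}\biggr)\,,\qquad
\max S\le\lambda_{\max}\biggl(A+Z^{-1}+\int\frac{yy^*\,\nu(\dd y)}{1-y^*Zy}\biggr)\,,
\]
where the second bound requires $y^*Zy<1$ on $\supp\nu$.
\item[(ii)] Suppose that $A=0$, that $\sigma_-^2\le\Sigma\le\sigma_+^2$, and that $r_-\le|y|\le r_+$ for $\nu$-almost all $y$. Then
\[
S\subset\bigl[(\sigma_--r_+)_+^2\,,(\sigma_++r_+)^2\bigr]\,,\qquad S\setminus\{0\}\subset\bigl[(r_--\sigma_+)_+^2\,,\infty\bigr)\,.
\]
\end{enumerate}
\end{proposition}

For $\Sigma=I$ and $|y_a|\le r$ we obtain $\lambda_1\le(1+r)^2+\varepsilon$. This is the bound of \cite{MSS}, now valid with high probability whenever $N^{1/p}\delta_p$ is small enough.

We next specialize to isotropic samples, which need not be bounded.

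\begin{theorem}[Bai--Yin law]\label{thm:BY}
There is a universal constant $D$ with the following property. For each $N$ let $y_1,\dots,y_n$ be independent copies of a vector $y\in\C^N$ with $\E yy^*=I/N$, and let $n/N\to\phi\in(0,\infty)$. Suppose that
\begin{enumerate}
\item[(i)] $N\,\P\bigl(\bigl||y|-1\bigr|>\varepsilon\bigr)\to0$ for every $\varepsilon>0$;
\item[(ii)] for each large $N$ there is $p\in[2,\log N]$ such that
\[
\sup_{|v|=1}\E|v^*y|^p\le N^{-2}(\log N)^{-Dp}\,.
\]
\end{enumerate}
Then the limits \eqref{BY} hold in probability for the matrix \eqref{H0}.
\end{theorem}

\begin{corollary}[Product states]\label{cor:product}
Let $y$ be given by \eqref{product}, where $d\ge2$ and $k\ge1$ vary in any way such that $N=d^k\to\infty$, and let $n/N\to\phi\in(0,\infty)$. Then \eqref{BY} holds in probability. Moreover, for large $N$, with probability at least $1-N^{-c}$ all eigenvalues lie within $N^{-c}$ of the support of the Marchenko--Pastur law with parameter $n/N$.
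\end{corollary}

\begin{remark}[Pairwise overlaps]\label{rem:pair}
Let $y'$ be an independent copy of $y$. The operator norm of $\E(yy^*)^{\otimes q}$ is at most its Hilbert--Schmidt norm, so that
\[
\sup_{|v|=1}\E|v^*y|^{2q}\le\bigl(\E|y^*y'|^{2q}\bigr)^{1/2}\,.
\]
Hence (ii) only asks that two samples be nearly orthogonal with high probability. For instance, let $y$ be an isotropic unit vector whose law is invariant under sign changes of the coordinates. By Khintchine's inequality with $2q\approx\log N$, Theorem~\ref{thm:BY} applies whenever $\max_i|y(i)|\le(\log N)^{-2D-1}$.
\end{remark}

\begin{remark}[Optimality]
The right-hand side of (ii) cannot be replaced by $O(N^{-2})$. Indeed, let $N$ be prime and $y$ uniform on $N+1$ mutually unbiased bases. Then $\E|v^*y|^p\le2N^{-2}$ for all $p\ge4$, by \cite{KR}. Two samples coincide with probability tending to $1-e^{-\phi^2/2}$, and in that case $\lambda_1\ge2$, which contradicts \eqref{BY} for $\phi\le1/9$.

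A logarithm is also necessary in Remark~\ref{rem:pair}. Split the coordinates into blocks of size $s$, and let $y$ have independent entries $\pm s^{-1/2}$ on one uniformly chosen block. If $s=o(\log N)$, some block receives far more than $s$ samples, and $\lambda_1\to\infty$. We have not tried to optimize $D$.
\end{remark}

\section{Tools}\label{sec:tools}

Throughout, $G=G(z):=(H-z)^{-1}$, and
\[
H^{(a)}:=H-y_ay_a^*\,,\qquad R^{(a)}:=(H^{(a)}-z)^{-1}\,.
\]
We denote by $y_a'$ a copy of $y_a$ that is independent of all the samples. We fix $p\ge2$ and abbreviate $\delta=\delta_p$ and $\gamma=\gamma_p$.

The following identities play the role of the cumulant expansion. They are immediate from the resolvent identity.

\begin{lemma}[Rank-one perturbation]\label{lem:rankone}
Let $R$ and $G$ be the resolvents at $z\notin\R$ of a bounded self-adjoint operator $H'$ and of $H'+yy^*$, where $|y|\le1$. With $t:=(1+y^*Ry)^{-1}$ we have
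\begin{equation}\label{rankone}
y^*G=t\,y^*R\,,\qquad R-G=Ryy^*G=t\,Ryy^*R\,,\qquad t=1-y^*Gy\,.
\end{equation}
In particular, $|t|\le1+|\im z|^{-1}$.
\end{lemma}

Taking for $H'$ a multiplication operator, we see that $|1+s|^{-1}\le1+|\im z|^{-1}$ whenever $s$ is the Stieltjes transform at $z$ of a compactly supported positive measure of mass at most one.

\begin{lemma}[Martingale bound]\label{lem:mart}
Let $F$ be a bounded function of $y_1,\dots,y_n$. For each $a$, let $F^{(a)}$ be a bounded function of $(y_b)_{b\ne a}$. Then
\[
\|F-\E F\|_p\le2p^{3/2}\biggl\|\Bigl(\sum_a|F-F^{(a)}|^2\Bigr)^{1/2}\biggr\|_p\,.
\]
\end{lemma}

\begin{proof}
Let $\E_a$ be the conditional expectation given $y_1,\dots,y_a$, and $\xi_a:=F-F^{(a)}$. The martingale differences of $F$ are $d_a=\E_a\xi_a-\E_{a-1}\xi_a$. Burkholder's inequality \cite{Bur} gives $\|F-\E F\|_p\le(p-1)\|(\sum_a|d_a|^2)^{1/2}\|_p$. The dual form of Doob's inequality \cite{Gar} states that $\|\sum_a\E_aX_a\|_q\le q\|\sum_aX_a\|_q$ for $q\ge1$ and $X_a\ge0$, and likewise with $\E_{a-1}$. Apply it with $q=p/2$ and $X_a=|\xi_a|^2$, after Jensen's inequality.
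\end{proof}

We use the Helffer--Sj\"ostrand formula \cite{Dav} with an extension of order nine. It is obtained by multiplying $\sum_{j\le9}f^{(j)}(\re z)(\ii\im z)^j/j!$ by a smooth cutoff in $\im z/\eta$.

\begin{lemma}[Helffer--Sj\"ostrand formula]\label{lem:HS}
Let $f\in C_c^{10}(\R)$ and $\eta\in(0,1]$. There is $\tilde f\in C_c^1(\C)$, supported in $\{\re z\in\supp f,\ |\im z|\le\eta\}$, with $|\partial_{\bar z}\tilde f(z)|\le C\eta^{-10}\|f\|_{C^{10}}|\im z|^9$, such that the functional
\[
\cI[F]:=\frac1\pi\int_\C\partial_{\bar z}\tilde f(z)\,F(z)\,\dd^2z
\]
satisfies $\cI[(\lambda-z)^{-1}]=f(\lambda)$ for $\lambda\in\R$. Moreover, $\cI[F]=0$ if $F$ is holomorphic near $\supp\tilde f$.
\end{lemma}

Finally, under \eqref{norm} the matrix Chernoff inequality \cite{Tro} reads
\begin{equation}\label{chernoff}
\P\biggl(\Bigl\|\sum_ay_ay_a^*\Bigr\|\ge t\biggr)\le N(e/t)^t\qquad(t\ge e)\,.
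\end{equation}

\section{The deterministic equation}\label{sec:det}

\subsection{Construction of the solution}
We use the Fock space model of a compound free Poisson element; see \cite{Spe}. Let $\cK:=\bigoplus_{j\ge0}L^2(\nu^{\otimes j};\C^N)$, whose zeroth summand is $\C^N$. Define $\cY=\cY_1+\cY_2$, from $\cK$ to $\bigoplus_{j\ge1}L^2(\nu^{\otimes j};\C)$, by
\[
(\cY_1\psi)_j(x_1,\dots,x_j):=x_j^*\psi_{j-1}(x_1,\dots,x_{j-1})\,,\qquad
(\cY_2\psi)_j(x_1,\dots,x_j):=x_j^*\psi_j(x_1,\dots,x_j)\,.
\]
Matrices act on $\cK$ pointwise. Then $\cY_1^*\cY_1=\Sigma$, and $\cY_2\cY_2^*$ is multiplication by $|x_j|^2$. Thus $\cH:=A+\cY^*\cY$ is self-adjoint with spectrum in $[-1,5]$. Let $M(z)$ and $\rho$ be the compressions to $\C^N$ of its resolvent and of its spectral measure. Clearly $\im M(z)>0$ for $\im z>0$.

Singling out the variable $x_1=y$ identifies $\cK$ with $\C^N\oplus L^2(\nu;\cK)$. In this decomposition the diagonal blocks of $\cH$ are $A+\Sigma$ and $\int^\oplus(\cH+yy^*)\,\nu(\dd y)$, where $y$ is regarded as a vector in the zeroth summand of $\cK$. The off-diagonal block sends $\psi_0$ to the function $y\mapsto yy^*\psi_0$. By Schur's complement formula and \eqref{rankone},
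\[
M^{-1}=A+\Sigma-z-\int yy^*\,\bigl(y^*(\cH+yy^*-z)^{-1}y\bigr)\,\nu(\dd y)=A-z+\Phi(M)\,.
\]
So $M$ solves \eqref{MDE}. Uniqueness follows from Lemma~\ref{lem:stab} below. By \eqref{rankone} again,
\begin{equation}\label{tau}
\tau_y(z):=\frac1{1+y^*M(z)y}=1-\int\frac{\mu_y(\dd\lambda)}{\lambda-z}\,,
\end{equation}
where $\mu_y$ is a positive measure of mass $|y|^2$.

\begin{proof}[Proof of Proposition~\ref{prop:S}]
Note that $S$ is contained in the spectrum of $\cH$. For (ii), the triangle inequality gives $\|\cY\|\le\sigma_++r_+$, $|\cY\psi|\ge(\sigma_--r_+)|\psi|$ and $|\cY^*\xi|\ge(r_--\sigma_+)|\xi|$. The claim follows, since $\cY^*\cY$ and $\cY\cY^*$ have the same nonzero spectrum.

For (i), which is in the spirit of Lehner's formula \cite{Leh}, put $\theta=x^*Zx$. We have $|x^*u'|^2\le\theta\,u'^*Z^{-1}u'$, and therefore
\[
\frac{|x^*u|^2}{1+\theta}-u'^*Z^{-1}u'\le|x^*u+x^*u'|^2\le\frac{|x^*u|^2}{1-\theta}+u'^*Z^{-1}u'\,,
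\]
the second inequality for $\theta<1$. Take $x=x_j$, $u=\psi_{j-1}$ and $u'=\psi_j$, integrate, and sum over $j\ge1$.
\end{proof}

\subsection{Stability and regularity}
Taking the imaginary part of \eqref{MDE} at $z=E+\ii\eta$ gives
\begin{equation}\label{ward}
\im M=M\biggl(\eta+\int yy^*\,|\tau_y|^2\,y^*(\im M)y\;\nu(\dd y)\biggr)M^*\,.
\end{equation}
The use of such an identity to obtain a contraction is standard; see \cite{HRS,AEK}.

\begin{lemma}[Stability]\label{lem:stab}
Let $z=E+\ii\eta$ with $\eta>0$. Suppose that $\im\tilde M>0$ and $\tilde M^{-1}=A-z+\Phi(\tilde M)+W$, where $\|W\|\le\eta/2$. Then
\[
\|\tilde M-M\|\le4\,(2+|z|+\eta^{-1})\,\eta^{-3}\|W\|\,.
\]
\end{lemma}

\begin{proof}
Write $Q=\im M$, $\tilde Q=\im\tilde M$, $\tilde\tau_y=(1+y^*\tilde My)^{-1}$ and $X=\tilde M-M$. Identity \eqref{ward}, and its analogue for $\tilde M$ with the outer factors in the opposite order, give
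\begin{align}
v^*Qv&=\eta|M^*v|^2+\int|v^*My|^2|\tau_y|^2\,y^*Qy\;\nu(\dd y)\,,\label{w1}\\
w^*\tilde Qw&\ge\frac\eta2|\tilde Mw|^2+\int|y^*\tilde Mw|^2|\tilde\tau_y|^2\,y^*\tilde Qy\;\nu(\dd y)\,.\label{w2}
\end{align}
In particular, $\|M\|\le1/\eta$ and $\|\tilde M\|\le2/\eta$. Also, $v^*Qv\le|v||M^*v|\le b|M^*v|^2$, where $b:=\|M^{-1}\|\le2+|z|+\eta^{-1}$. Hence the integral in \eqref{w1} is at most $(1-\eta/b)\,v^*Qv$.

Subtracting the two equations, we find
\[
X=M\biggl(\int yy^*\,\tau_y\tilde\tau_y\,y^*Xy\;\nu(\dd y)-W\biggr)\tilde M\,.
\]
Let $\kappa$ be the least number such that $|v^*Xw|\le\kappa(v^*Qv)^{1/2}(w^*\tilde Qw)^{1/2}$ for all $v,w$. By Cauchy--Schwarz, \eqref{w1} and \eqref{w2},
\[
\kappa\le\kappa(1-\eta/b)^{1/2}+\sqrt2\,\|W\|/\eta\,.
\]
Thus $\kappa\le2\sqrt2\,b\,\eta^{-2}\|W\|$. We conclude using $\|X\|\le\sqrt2\,\kappa/\eta$.
\end{proof}

The function $M$ is holomorphic on $\C\setminus S$. We need the same for $\tau_y$ and $M^{-1}$.

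\begin{lemma}\label{lem:reg}
For $\nu$-almost every $y$ we have $\supp\mu_y\subset S$. Hence $\tau_y$ and $M^{-1}=A-z+\int yy^*\tau_y\,\nu(\dd y)$ are holomorphic on $\C\setminus S$, and with $d=\dist(z,S)$,
\[
|\tau_y|\le1+d^{-1}\,,\qquad\|M'\|\le d^{-2}\,,\qquad\|M^{-1}\|\le2+|z|+d^{-1}\,.
\]
\end{lemma}

\begin{proof}
Let $J$ be a bounded open interval whose closure avoids $S$, and let $g\ge0$ be continuous with compact support in $J$. By \eqref{ward},
\[
\tr\im M(z)\ge\int|M(z)y|^2\,\bigl(-\im\tau_y(z)\bigr)\,\nu(\dd y)\,.
\]
Put $z=\lambda+\ii\eta$, integrate against $g(\lambda)\,\dd\lambda$, and let $\eta\downarrow0$. The left-hand side tends to zero. By \eqref{tau} and Fatou's lemma,
\[
\int\nu(\dd y)\int g(\lambda)\,|M(\lambda)y|^2\,\mu_y(\dd\lambda)=0\,.
\]
Near $J$ the function $\tau_y$ is meromorphic, and it is real on $J$. So on $J$ the measure $\mu_y$ consists of atoms at points where $y^*M(\lambda)y=-1$, and there $M(\lambda)y\ne0$. Thus $\mu_y(J)=0$ for almost every $y$. Countably many such intervals cover $\R\setminus S$.
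\end{proof}

\section{Convergence of the resolvent}\label{sec:resolvent}

In this section we prove Theorem~\ref{thm:entries}. It is a consequence of the following isotropic estimate. As in \cite{HKR}, we work with a self-consistent equation for the whole matrix rather than for its trace.

\begin{proposition}\label{prop:res}
For $|z|\le10$, $z\notin\R$, and unit vectors $v,w$,
\[
\|v^*(G-M)w\|_p\le C\gamma|\im z|^{-9}\,.
\]
The same bound holds with $G$ replaced by any $R^{(a)}$.
\end{proposition}

\begin{proof}
Taking adjoints, we may assume that $\eta:=\im z>0$. Set $\tilde M:=\E G$, so that $\im\tilde M>0$.

Step 1: fluctuations. Since $\sum_ay_ay_a^*=(H-z)+(z-A)$, we have the deterministic bound
\begin{equation}\label{sum}
\sum_a|y_a^*Gw|^2=(Gw)^*w+(Gw)^*(z-A)Gw\le C\eta^{-2}\,.
\end{equation}
By \eqref{rankone}, $v^*(R^{(a)}-G)w=(v^*R^{(a)}y_a)(y_a^*Gw)$. As $R^{(a)}$ is independent of $y_a$,
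\[
\E\max_a|v^*R^{(a)}y_a|^p\le\sum_a\E|v^*R^{(a)}y_a|^p\le(\delta/\eta)^p\,.
\]
Together with Lemma~\ref{lem:mart} and \eqref{sum}, this yields
\begin{equation}\label{fluct}
\|v^*(G-\tilde M)w\|_p\le C\gamma\eta^{-2}\,,\qquad\|v^*(R^{(a)}-G)w\|_p\le\delta\eta^{-2}\,.
\end{equation}

Step 2: the expectation. Let $\tilde\tau_y=(1+y^*\tilde My)^{-1}$, so that $|\tilde\tau_y|\le C/\eta$ by the remark after Lemma~\ref{lem:rankone}. From $(H-z)G=I$ we get
\[
(A-z+\Phi(\tilde M))\tilde M=I-\Delta\,,\qquad\Delta:=\sum_a\E\bigl[y_ay_a^*G-\tilde\tau_{y_a}y_ay_a^*\tilde M\bigr]\,.
\]
By \eqref{rankone},
\[
y_a^*G-\tilde\tau_{y_a}y_a^*R^{(a)}=\tilde\tau_{y_a}\bigl(y_a^*(\tilde M-R^{(a)})y_a\bigr)\,y_a^*G\,.
\]
Moreover, $(y_a,R^{(a)})$ and $(y_a',R^{(a)})$ have the same law, and $\E[G\,|\,y_a']=\tilde M$. Using \eqref{rankone} once more, we obtain
\begin{align*}
v^*\Delta w={}&\sum_a\E\Bigl[\tilde\tau_{y_a}\,(v^*y_a)\,\bigl(y_a^*(\tilde M-R^{(a)})y_a\bigr)\,(y_a^*Gw)\Bigr]\\
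&+\sum_a\E\Bigl[\tilde\tau_{y_a'}\,(v^*y_a')\,\bigl(y_a'^*R^{(a)}y_a\bigr)\,(y_a^*Gw)\Bigr]\,.
\end{align*}
Conditionally on $y_a$, the quadratic form in the first line has $L^2$ norm at most $C\gamma\eta^{-2}$, by \eqref{fluct}. Conditionally on $y_a'$, the factor $y_a'^*R^{(a)}y_a$ has $L^2$ norm at most $\delta/\eta$. Since $\sum_a\E|v^*y_a|^2\le1$, Cauchy--Schwarz and \eqref{sum} give $\|\Delta\|\le C\gamma\eta^{-4}$.

Step 3: conclusion. Suppose that $\gamma\le c\eta^6$. Then $\|\Delta\|\le1/2$, and
\[
\|\tilde M^{-1}\|\le2\|A-z+\Phi(\tilde M)\|\le C/\eta\,.
\]
Thus $\tilde M$ satisfies the equation of Lemma~\ref{lem:stab} with $W=\Delta\tilde M^{-1}$, and $\|W\|\le C\gamma\eta^{-5}\le\eta/2$. Hence $\|\tilde M-M\|\le C\gamma\eta^{-9}$. If $\gamma>c\eta^6$, the same bound follows from $\|\tilde M-M\|\le2/\eta$. Combining it with \eqref{fluct} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entries}]
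Fix a smooth function $\chi_0$ with $\mathbf 1_{[-1,5]}\le\chi_0\le\mathbf 1_{[-2,6]}$. For $h\chi_0$, the bound \eqref{entries} follows from Proposition~\ref{prop:res}, Lemma~\ref{lem:HS} with $\eta=1$, and Minkowski's inequality. Taking $h=1$, we find that $T:=I-\chi_0(H)\ge0$ satisfies $\|v^*Tv\|_p\le C\gamma$. The remaining function $h(1-\chi_0)$ vanishes on $S$, and
\[
|v^*h(H)Tw|\le\|h\|_{C^0}(v^*Tv+w^*Tw)\,.\qedhere
\]
\end{proof}

The same proof shows that \eqref{entries} holds with $H$ replaced by any $H^{(a)}$, for the same measure $\rho$.

\section{Absence of outliers}\label{sec:outliers}

In this section we prove Theorem~\ref{thm:main}. For a Borel set $U\subset\R$ define
\[
\cN(U):=\E\tr\mathbf 1_U(H)+\sup_{\|T\|\le1}\sum_a\E\bigl|\mathbf 1_U(H^{(a)})Ty_a\bigr|^2\,,
\]
where the supremum runs over deterministic matrices. The second term is needed to close the recursion. Since $\sum_a\E|y_a|^2=\tr\Sigma\le N$, we have $\cN(U)\le2N$.

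\begin{proposition}\label{prop:half}
Let $\eta\in(0,1/10]$, and let $U\subset[-2/\eta,2/\eta]$ be a compact set with $\dist(U,S)\ge6\eta$. Then
\[
\cN(U)\le\frac12\,\cN\bigl(U+[-5\eta,5\eta]\bigr)+N(C\gamma\eta^{-C})^p\,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\varepsilon/(10L)$ and $U=\{\lambda\in[-1,L+7]:\dist(\lambda,S)\ge\varepsilon\}$. Proposition~\ref{prop:half} applies to $U+[-5l\eta,5l\eta]$ for $l=0,\dots,L-1$. Iterating it gives
\[
\E\tr\mathbf 1_U(H)\le\cN(U)\le2N2^{-L}+2N(C\gamma\eta^{-C})^p\,.
\]
It remains to note that $H\ge-1$, and that $\P(\lambda_1>L+7)\le N2^{-L}$ by \eqref{chernoff}.
\end{proof}

The rest of the section is devoted to Proposition~\ref{prop:half}. We write $X\lesssim Y$ for $X\le C\eta^{-C}Y$.

\subsection{The self-consistent equation}
Let $U_j:=U+[-j\eta,j\eta]$. By mollification, choose smooth functions $f$ and $\chi$ with
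\[
\mathbf 1_U\le f\le\mathbf 1_{U_1}\,,\qquad\mathbf 1_{U_4}\le\chi\le\mathbf 1_{U_5}\,,\qquad\|f\|_{C^{10}}+\|\chi\|_{C^{10}}\lesssim1\,.
\]
Both vanish on $S$. The sets
\[
\cD:=\{\re z\in U_1,\ |\im z|\le\eta\}\,,\qquad\cD':=\{\re z\in U_2,\ |\im z|\le2\eta\}
\]
have area at most $C$. Let $\cI$ be the functional of Lemma~\ref{lem:HS} for $f$ and $\eta$. It annihilates functions that are holomorphic near $\cD$, and with $\omega:=|\im z|$ it satisfies
\begin{equation}\label{Ibound}
|\cI[F]|\lesssim\int_\cD\omega^9\,|F(z)|\,\dd^2z\,.
\end{equation}

Define
\[
B(z):=M(z)^{-1}M'(z)\,,\qquad w_y(z):=\tau_yBy-\tau_y^2\,(y^*M'y)\,y\,.
\]
By Lemma~\ref{lem:reg}, these are holomorphic near $\cD'$, and on $\cD'$ we have $\|B\|+|\tau_y|\lesssim1$ and $|w_y|\lesssim|y|$.

\begin{lemma}\label{lem:sc}
We have
\begin{equation}\label{sc}
\E\tr f(H)=\sum_a\E\,\cI\bigl[y_a^*R^{(a)}w_{y_a}-y_a^*GBy_a\bigr]+\sum_a\E\,\cI\bigl[y_a'^*(G-R^{(a)})w_{y_a'}\bigr]\,.
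\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{MDE} in $z$ gives
\[
I=M^{-1}M'M^{-1}-\int\tau_y^2\,(y^*M'y)\,yy^*\,\nu(\dd y)=B(A-z)+\int w_yy^*\,\nu(\dd y)\,.
\]
Multiply by $G$ and take the trace. Then subtract the identity
\[
\tr B=\tr GB(H-z)=\tr GB(A-z)+\sum_ay_a^*GBy_a\,.
\]
The result is
\[
\tr G-\tr B=\int y^*Gw_y\,\nu(\dd y)-\sum_ay_a^*GBy_a\,.
\]
Now apply $\cI$, which sends $\tr G$ to $\tr f(H)$ and $\tr B$ to zero, and take the expectation. The claim follows because $(y_a,R^{(a)})$ and $(y_a',R^{(a)})$ have the same law.
\end{proof}

\subsection{Splitting the resolvent}
Fix $a$, and abbreviate $y=y_a$, $y'=y_a'$, $R=R^{(a)}$ and $\tau=\tau_y$. Set
\[
R_\rin:=\bigl(1-\chi(H^{(a)})\bigr)R\,,\qquad R_\rout:=\chi(H^{(a)})R\,,\qquad P:=\mathbf 1_{U_5}(H^{(a)})\,,\qquad m:=y^*\chi(H^{(a)})y\,.
\]
The matrix $R_\rin$ extends holomorphically to a neighbourhood of $\cD'$, and $\|R_\rin\|\le1/\eta$ on $\cD'$. For every vector $u$,
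\begin{equation}\label{out}
|u^*R_\rout y|+|y^*R_\rout u|\le2\omega^{-1}m^{1/2}|Pu|\,,\qquad|y^*R_\rout y|\le\omega^{-1}m\,,\qquad m\le|Py|^2\,.
\end{equation}
If a scalar is linear in $R$, the subscripts ``in'' and ``out'' indicate that $R$ has been replaced by $R_\rin$ or $R_\rout$. We write
\[
s:=y^*Ry\,,\qquad b:=y^*RBy\,,\qquad s_0:=y^*My\,,\qquad b_0:=y^*MBy=y^*M'y\,,\qquad t:=(1+s)^{-1}\,.
\]

Let $\theta\in(0,\eta/4]$ be a parameter, to be chosen at the end. No constant below depends on it. Define the event
\[
\Omega:=\Bigl\{m\le\theta\,,\ \sup_\cD\bigl(|s_\rin-s_0|+|b_\rin-b_0|\bigr)\le\theta\Bigr\}\,.
\]

\begin{lemma}\label{lem:good}
Almost surely, $\P(\Omega^c\,|\,y)\le\varpi:=(C\gamma\eta^{-C}/\theta)^p$.
\end{lemma}

\begin{proof}
Condition on $y$, which is independent of $H^{(a)}$. For $z\in\cD'$, the function $h_z(\lambda)=(1-\chi(\lambda))/(\lambda-z)$ satisfies
\[
\|h_z\|_{C^{10}}\lesssim1\,,\qquad h_z(H^{(a)})=R_\rin(z)\,,\qquad\int h_z\,\dd\rho=M(z)\,.
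\]
Also, $\int\chi\,\dd\rho=0$. By \eqref{entries} for $H^{(a)}$, the conditional $L^p$ norms of $m$, $s_\rin-s_0$ and $b_\rin-b_0$ are therefore $\lesssim\gamma$, for each $z\in\cD'$.

If $F$ is holomorphic near $\cD'$, the mean value property gives
\begin{equation}\label{mean}
\sup_\cD|F|\le\frac1{\pi\eta^2}\int_{\cD'}|F|\,\dd^2z\,.
\end{equation}
So the same $L^p$ bounds hold for the suprema over $\cD$, and we conclude by Markov's inequality.
\end{proof}

On $\cD$ we have $|\tau|\le2/\eta$. Hence, on $\Omega$, the function $t_\rin:=(1+s_\rin)^{-1}$ is holomorphic near $\cD$. Recalling that $|t|\le2/\omega$ by Lemma~\ref{lem:rankone}, and using \eqref{out}, we find on $\Omega$ and for $z\in\cD\setminus\R$ that
\begin{equation}\label{tbounds}
|t_\rin|\lesssim1\,,\qquad|t_\rin-\tau|\lesssim\theta\,,\qquad t-t_\rin=-t\,t_\rin s_\rout\,,\qquad|t-\tau|\lesssim\theta\omega^{-2}\,.
\end{equation}

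\subsection{The error terms}
The next two lemmas estimate the two sums in \eqref{sc}.

\begin{lemma}\label{lem:first}
We have
\[
\E\bigl|\cI[y^*GBy-y^*Rw_y]\bigr|\lesssim\theta\int_\cD\E\bigl(|Py|^2+|PBy|^2\bigr)\,\dd^2z+\varpi\,\E|y|^2\,.
\]
\end{lemma}

\begin{proof}
By \eqref{rankone} we have $y^*GBy=tb$, and by definition $y^*Rw_y=\tau b-\tau^2b_0s$. On $\Omega$, the identity in \eqref{tbounds} gives
\[
tb-\tau b+\tau^2b_0s=\bigl[t_\rin b_\rin-\tau b_\rin+\tau^2b_0s_\rin\bigr]+(t-\tau)\,b_\rout-\bigl(t\,t_\rin b_\rin-\tau^2b_0\bigr)s_\rout\,.
\]
The square bracket is holomorphic near $\cD$, so $\cI$ annihilates it. By \eqref{tbounds} and the definition of $\Omega$, the coefficients of $b_\rout$ and $s_\rout$ are $\lesssim\theta\omega^{-2}$ in absolute value. By \eqref{out},
\[
|b_\rout|+|s_\rout|\le C\omega^{-1}\bigl(|Py|^2+|PBy|^2\bigr)\,.
\]
Together with \eqref{Ibound}, this bounds the contribution of $\Omega$.

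On $\Omega^c$ we use the deterministic bound $|y^*GBy|+|y^*Rw_y|\lesssim\omega^{-1}|y|^2$ and Lemma~\ref{lem:good}.
\end{proof}

\begin{lemma}\label{lem:second}
Let $v$ and $w(z)$ be vectors determined by $y'$. Suppose that $w$ is holomorphic near $\cD'$ and that $|v|+|w(z)|\lesssim|y'|$ on $\cD'$. Then
\[
\E\bigl|\cI[v^*(R-G)w]\bigr|\lesssim\theta\int_\cD\E\bigl(|Py|^2+|Pv|^2+|Pw|^2\bigr)\,\dd^2z+\varpi\,\E|y'|^2\,.
\]
\end{lemma}

\begin{proof}
Let $\alpha:=v^*Ry$ and $\beta:=y^*Rw$, so that $v^*(R-G)w=t\alpha\beta$ by \eqref{rankone}. Conditionally on $y'$ and $H^{(a)}$, both $\alpha_\rin$ and $\beta_\rin$ are linear forms in $y$ or $\bar y$, and their $L^p$ norms are $\lesssim\delta$ by \eqref{delta}. Using \eqref{mean} and Lemma~\ref{lem:good}, and enlarging the constants in $\varpi$, we find that the event
\[
\Omega':=\Omega\cap\Bigl\{\sup_\cD\bigl(|\alpha_\rin|+|\beta_\rin|\bigr)\le\theta\Bigr\}
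\]
satisfies $\P(\Omega'^c\,|\,y')\le2\varpi$. On $\Omega'^c$ we use $|v^*(R-G)w|\lesssim\omega^{-1}|y'|^2$, which produces the last term of the claim.

On $\Omega'$ we write
\[
t\alpha\beta=t_\rin\alpha_\rin\beta_\rin+t\bigl(\alpha_\rout\beta_\rout+\alpha_\rout\beta_\rin+\alpha_\rin\beta_\rout\bigr)-t\,t_\rin s_\rout\alpha_\rin\beta_\rin\,.
\]
The first term is annihilated by $\cI$. By \eqref{out} and $m\le\theta$,
\begin{gather*}
|\alpha_\rout\beta_\rout|\le C\theta\omega^{-2}|Pv||Pw|\,,\qquad|s_\rout\alpha_\rin\beta_\rin|\le\theta^2\omega^{-1}|Py|^2\,,\\
|\alpha_\rout\beta_\rin|+|\alpha_\rin\beta_\rout|\le C\theta\omega^{-1}|Py|\,\bigl(|Pv|+|Pw|\bigr)\,.
\end{gather*}
We conclude using $|t|\le2/\omega$, $|t_\rin|\lesssim1$ and \eqref{Ibound}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:half}}
We restore the index $a$ and write $P_a$ for $P$. For each fixed $z\in\cD$, the definition of $\cN$ gives
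\[
\sum_a\E\bigl(|P_ay_a|^2+|P_aBy_a|^2+|P_aw_{y_a}|^2\bigr)\lesssim\cN(U_5)\,,
\]
and the same holds with $y_a'$ in place of $y_a$. Insert Lemma~\ref{lem:first}, and Lemma~\ref{lem:second} with $v=y_a'$ and $w=w_{y_a'}$, into \eqref{sc}. Since $\sum_a\E|y_a|^2\le N$, we get
\begin{equation}\label{trf}
\E\tr f(H)\lesssim\theta\,\cN(U_5)+N\varpi\,.
\end{equation}

Next, let $\|T\|\le1$ and $v_a:=Ty_a'$. Since $\mathbf 1_U\le f$,
\[
\sum_a\E\bigl|\mathbf 1_U(H^{(a)})Ty_a\bigr|^2\le\sum_a\E\,v_a^*f(H^{(a)})v_a
=\E\tr\bigl(f(H)\,T\Sigma T^*\bigr)+\sum_a\E\,\cI\bigl[v_a^*(R^{(a)}-G)v_a\bigr]\,.
\]
The first term on the right is at most $\E\tr f(H)$. The second is $\lesssim\theta\cN(U_5)+N\varpi$ in absolute value, by Lemma~\ref{lem:second} with $v=w=v_a$. Together with \eqref{trf}, this shows that
\[
\cN(U)\le C_1\eta^{-C_1}\bigl(\theta\,\cN(U_5)+N\varpi\bigr)
\]
for a universal constant $C_1\ge2$. The choice $\theta=\eta^{C_1}/(2C_1)$ proves the proposition.\qed

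\section{The Bai--Yin law}\label{sec:BY}

In this section multiplicative constants may depend on $\phi$. We take $D=C+3$, where $C$ is the exponent in \eqref{main}.

\begin{proof}[Proof of Theorem~\ref{thm:BY}]
Step 1: truncation. By (i), there is a sequence $\varepsilon_N\to0$ such that the event $\Xi=\{||y|-1|>\varepsilon_N\}$ has probability $q=o(1/N)$. Jensen's inequality and (ii) give
\begin{equation}\label{jensen}
N^{-p/2}\le N^{-2}(\log N)^{-Dp}\,,
\end{equation}
and in particular $p\ge4$. By H\"older's inequality, for every unit vector $v$ and large $N$,
\[
N\,\E|v^*y|^2\mathbf 1_\Xi\le N^{1-4/p}q^{1-2/p}\le(Nq)^{1/2}\longrightarrow0\,.
\]
With probability $1-o(1)$, no sample falls in $\Xi$. We may therefore replace the law of $y$ by its conditional law given $\Xi^c$. Then $|y|=1+o(1)$ uniformly, $\|\Sigma-\phi I\|\to0$, and
\begin{equation}\label{Ndelta}
N\delta_p^p\le C(\log N)^{-Dp}\,.
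\end{equation}

Step 2: the outer bounds. Apply Theorem~\ref{thm:main} with fixed $\varepsilon$ and $L=\lceil2\log_2N\rceil$. By \eqref{Ndelta} and $p\le\log N$, the right-hand side of \eqref{main} tends to zero. Proposition~\ref{prop:S}~(ii) then shows that, in probability,
\[
\lambda_1\le(1+\sqrt\phi)^2+o(1)\,,\qquad\lambda_N\ge(\sqrt\phi-1)_+^2-o(1)\,.
\]

Step 3: the smallest nontrivial eigenvalue for $\phi<1$. Here $\lambda_n$ is the least eigenvalue of the Gram matrix $K=(y_a^*y_b)_{a,b}$. We must rule out that it is close to the point $0\in S$. Let $x_1,\dots,x_n$ be independent of the samples and of each other, and uniform on $\{\pm N^{-1/2}\}^N$. Let $K'$ be their Gram matrix. By the classical Bai--Yin theorem \cite{BY}, with probability $1-o(1)$ we have $c_\phi\le K'\le4$, where $c_\phi:=(1-\sqrt\phi)^2/2$.

Fix $\vartheta\in(0,1)$, and consider the vectors $\hat y_a:=y_a\oplus\vartheta x_a\in\C^{2N}$. Their Gram matrix is $K+\vartheta^2K'$. They satisfy
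\[
|\hat y_a|\ge1-o(1)\,,\qquad\Bigl\|\sum_a\E\hat y_a\hat y_a^*\Bigr\|\le\phi+o(1)\,.
\]
By Khintchine's inequality and \eqref{jensen}, they also satisfy \eqref{Ndelta} with an extra factor $(Cp)^{p/2}$, which our choice of $D$ absorbs.

Apply Theorem~\ref{thm:main} and Proposition~\ref{prop:S}~(ii) to $\sum_a\hat y_a\hat y_a^*$, with $\varepsilon=c_\phi\vartheta^2/2$. With probability $1-o(1)$, every eigenvalue of $K+\vartheta^2K'$ is either below $\varepsilon$ or above $(1-\sqrt\phi)^2-2\varepsilon$. The first alternative is impossible, because $K+\vartheta^2K'\ge c_\phi\vartheta^2$. Hence
\[
\lambda_n\ge(1-\sqrt\phi)^2-2\varepsilon-4\vartheta^2\,.
\]
As $\vartheta$ is arbitrary, $\lambda_n\ge(1-\sqrt\phi)^2-o(1)$ in probability.

Step 4: the inner bounds. Let $m_\phi$ be the Stieltjes transform of the Marchenko--Pastur law, so that $1/m_\phi=-z+\phi/(1+m_\phi)$. For fixed $z$ with $\im z>0$, Step 1 shows that $m_\phi I$ satisfies \eqref{MDE} up to an error $o(1)$ in operator norm. By Lemma~\ref{lem:stab}, $\|M(z)-m_\phi(z)I\|\to0$. Since $\gamma_p\to0$, Theorem~\ref{thm:entries} implies that the eigenvalue distribution of $H$ converges in probability to the Marchenko--Pastur law. That law has mass $(1-\phi)_+$ at zero and a positive density between its edges. This gives the remaining inequalities
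\[
\lambda_1\ge(1+\sqrt\phi)^2-o(1)\,,\qquad\lambda_{n\wedge N}\le(1-\sqrt\phi)^2+o(1)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
The vector $y$ is isotropic and has unit length. For $x$ uniform on the unit sphere of $\C^d$, the matrix $\E(xx^*)^{\otimes4}$ is the projection onto the symmetric tensors divided by
\[
\binom{d+3}4=\prod_{j=1}^4\Bigl(1+\frac{d-1}j\Bigr)\ge\prod_{j=1}^4d^{1/j}=d^{25/12}\,,
\]
where we used Bernoulli's inequality. Taking the tensor product over the $k$ factors, we get
\[
\sup_{|v|=1}\E|v^*y|^8\le\bigl\|\E(yy^*)^{\otimes4}\bigr\|\le N^{-25/12}\,.
\]
So Theorem~\ref{thm:BY} applies with $p=8$.

For the second claim, note that the solution of \eqref{MDE} is scalar, so $S$ is exactly the support of the Marchenko--Pastur law with parameter $n/N$. Since $N\delta_8^8\le CN^{-1/12}$, it suffices to apply Theorem~\ref{thm:main} with $L=\lceil2\log_2N\rceil$ and $\varepsilon=N^{-c}$ for a small universal $c$.
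\end{proof}

\end{document}
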